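\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Divergence of Walsh series of continuous functions:\\ The Kahane--Katznelson problem}
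\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every set of measure zero, we construct a real continuous function whose Walsh--Fourier series diverges unboundedly at each point of the set. This settles the Kahane--Katznelson problem for the Walsh system. The result holds for all Vilenkin systems, bounded or not, and the functions with this property form a prevalent set, although they may form a meagre one. In the Walsh case, we also characterize the sets on which a given exponent of divergence can be reached.
\end{abstract}

\tableofcontents

\section{Introduction}

By Carleson's theorem \cite{Car}, the trigonometric Fourier series of a continuous function can only diverge on a set of measure zero. J.-P. Kahane and Y. Katznelson proved in 1966 that nothing more can be said about the size of this set: For every null set $E$ of the circle, some continuous function has a Fourier series which diverges at each point of $E$, see \cite{KK}. V. V. Buzdalin later showed that the function can be chosen real-valued, see \cite{Buz}.

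The analogue of Carleson's theorem for the Walsh system is due to P. Billard \cite{Bil} and P. Sj\"olin \cite{Sjo}, but only partial converses have been obtained. Let us say that $E$ is a \emph{set of divergence} for a class of functions if the series of one function of the class diverges at every point of $E$. D. C. Harris and W. R. Wade proved that every null set is a set of divergence for $L^p$, $1<p<\infty$ (a result also due to Sh. V. Kheladze), and they exhibited uncountable sets of divergence for continuous functions, see \cite{HW}. V. M. Bugadze extended the first result to $L^\infty$ in \cite{Bug}. It was further generalized by G. A. Karagulyan to operators with a localization property \cite{Kar10}, and by G. G. Oniani to homogeneous Banach spaces satisfying additional regularity conditions \cite{Oni}. For continuous functions, the best result that we know of is the theorem of Harris, according to which every \emph{compact} null set is a set of divergence, see \cite{Har}. Whether the same is true of an arbitrary null set is the Kahane--Katznelson problem for the Walsh system. We refer to the survey \cite{Wade} for its background, and to the last section of \cite{Kar23}, where it is Open Problem (3). The trigonometric proof relies on the logarithm of a holomorphic function with positive real part, and this tool has no counterpart for the real-valued Walsh characters.

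We solve this problem in the affirmative: For every null set $E$, we will find a real continuous function $f$ whose Walsh partial sums satisfy
\[
\forall x\in E,\qquad \limsup_{n\to\infty}|S_nf(x)|=+\infty .
\]
Continuity can be understood on the dyadic group or, in the usual and stronger sense, on $[0,1]$. The result will be proved in the following setting.

\begin{definition}
Let $G$ be a compact abelian group whose dual is the union of finite subgroups $\{1\}=\Gamma_0\subset\Gamma_1\subset\cdots$, where $\Gamma_{j+1}/\Gamma_j$ is cyclic of order $p_j\geq2$ and is generated by the class of a character $r_j$. Let $M_j=\#\Gamma_j$. The associated Vilenkin system is the sequence
\[
\psi_n=\prod_{j}r_j^{n_j},\qquad\text{where}\quad n=\sum_j n_jM_j,\quad 0\leq n_j<p_j .
\]
For $f\in L^1(G)$, we write
\[
\widehat f(n)=\int_G f\,\overline{\psi_n},\qquad S_nf=\sum_{k<n}\widehat f(k)\psi_k,\qquad S^*f=\sup_n|S_nf| .
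\]
\end{definition}

Integrals are taken with respect to the Haar probability measure, and $|A|$ denotes the measure of $A$.

\begin{remark}
The sequence $(p_j)$ is not assumed to be bounded, nor $G$ to be a direct product; the groups of $p$-adic integers are included.
\end{remark}

\begin{remark}\label{rem:interval}
The Walsh system, in Paley's order, corresponds to $G=(\ZZ/2\ZZ)^{\mathbb N}$ and $r_j(x)=(-1)^{x_j}$. The map $\pi(x)=\sum_jx_j2^{-j-1}$ is continuous and sends the Haar measure to the Lebesgue measure. Through $f\mapsto f\circ\pi$, we regard $C([0,1])$ as a closed subspace of $C(G)$. Results on a null set $E\subset[0,1]$ are obtained by considering $\pi^{-1}(E)$.
\end{remark}

Throughout the paper, $X$ denotes the real Banach space $C(G)$ or, in the Walsh case, either of the real spaces $C(G)$ and $C([0,1])$.

Our starting point is the method of \emph{saturating random series}, which C. Esser and S. Jaffard introduced in \cite{EJ} to study wavelet series. They attach independent random variables to successive blocks of scales, in such a way that each block has a good chance of producing a large term at any given point. Failure on many blocks is then so unlikely that the resulting lower bound holds at \emph{every} point, and the law of the series serves as a transverse measure in the proof of prevalence. Three changes are needed in order to use this idea here. The blocks of scales must depend on the point, and they will be given by stopping times. Their contributions must add up inside a single partial sum, while the function itself stays bounded. Finally, the probability of failure is too large for a union bound over all points. It will however allow us to replace a set $A$ by a subset of measure at most $|A|^2$, and this step can be iterated at a summable cost.

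In Section \ref{sec:sums}, we collect elementary facts on partial sums, together with upper bounds on their size. Section \ref{sec:poly} is the core of the paper: Theorem \ref{th:poly} states that, for any closed and open set $A$, some polynomial bounded by $1$ has a partial sum of order $\log(1/|A|)$ at every point of $A$. The Kahane--Katznelson problem is solved in Section \ref{sec:prev}, see Theorem \ref{th:main}, where we also describe the sets on which the partial sums can grow like a given power of $\log n$. In Section \ref{sec:baire}, we show that these prevalent results fail in the sense of Baire categories.

\section{Partial sums and their size}\label{sec:sums}

The \emph{cells of generation $j$} are the $M_j$ cosets of the annihilator of $\Gamma_j$. Two cells are either nested or disjoint, and cells form a basis of the topology of $G$. A cell of generation $j$ splits into $p_j$ cells of generation $j+1$, on which $r_j$ takes $p_j$ equally spaced values of the unit circle. Let $\cF_j$ be the algebra generated by the cells of generation $j$, let $\EE_j$ be the corresponding conditional expectation, and let $\Delta_j=\EE_{j+1}-\EE_j$. The space $\cP_N$ of complex $\cF_N$-measurable functions is spanned by $\Gamma_N=\{\psi_n:n<M_N\}$, and the elements of $\bigcup_N\cP_N$ are called \emph{polynomials}. Note that
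\begin{equation}\label{eq:shift}
\psi_{kM_N+n}=\psi_{kM_N}\,\psi_n\qquad\text{for } k\geq0,\ 0\leq n<M_N .
\end{equation}

For $0\leq a<p_j$, let $\Pi_{j,a}$ be the orthogonal projection onto the span of $\bigcup_{b=1}^a r_j^{-b}\Gamma_j$. In particular, $\Pi_{j,0}=0$ and $\Pi_{j,p_j-1}=\Delta_j$. The next identity is classical and goes back to R. E. A. C. Paley \cite{Pal}.

\begin{lemma}\label{lem:paley}
If $f\in\cP_N$ and $n=\sum_{j<N}n_jM_j$ with $0\leq n_j<p_j$, then $\psi_nf\in\cP_N$ and
\[
S_n(\psi_nf)=\psi_n\sum_{j<N}\Pi_{j,n_j}f .
\]
\end{lemma}

\begin{proof}
The function $\overline{\psi_n}\,S_n(\psi_nf)$ is the projection of $f$ onto the span of the $\psi_k\overline{\psi_n}$, $k<n$. Let us sort these integers $k$ according to the largest $j$ such that $k_j\neq n_j$. Then $k_j<n_j$ and the lower digits are free, so that $\psi_k\overline{\psi_n}$ runs through $\bigcup_{b=1}^{n_j}r_j^{-b}\Gamma_j$.
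\end{proof}

It will be convenient to treat different parts of a set with different polynomials.

\begin{definition}
The cost of a set $A\in\cF_N$ is
\[
\cost_N(A)=\inf\sum_i\|P_i\|_\infty ,
\]
where the infimum is taken over the finite families $(P_i)$ in $\cP_N$ such that, for every $x\in A$, there exists $i$ with $S^*P_i(x)\geq1$.
\end{definition}

The cost is subadditive. It is at most $1$, as shown by the constant function $1$, and it is positive if $A\neq\emptyset$, because $S^*P\leq M_N\|P\|_\infty$ on $\cP_N$. The usual device of shifting frequencies turns a family into a single polynomial.

\begin{lemma}\label{lem:concat}
If $A\in\cF_N$ is not empty, there exists a polynomial $P$ in the span of $\{\psi_n:n<M_N^2\}$ such that $\|P\|_\infty\leq1$ and $S^*P\geq1/(4\cost_N(A))$ on $A$.
\end{lemma}

\begin{proof}
Pick an admissible family $P_0,P_1,\dots$ such that $s=\sum_i\|P_i\|_\infty\leq2\cost_N(A)$. One polynomial per cell of generation $N$ is enough, so we may assume that it has at most $M_N$ members. Let $P=s^{-1}\sum_i\psi_{iM_N}P_i$. By \eqref{eq:shift},
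\[
S_{iM_N+n}P-S_{iM_N}P=s^{-1}\psi_{iM_N}S_nP_i\qquad\text{for }0\leq n\leq M_N,
\]
so that $2S^*P\geq1/s$ on $A$.
\end{proof}

\subsection{Upper bounds for the Walsh system}

In this subsection, we only consider the Walsh system. Sj\"olin proved in \cite{Sjo} that there exist constants $C,c>0$ such that, for every non-zero bounded function $f$,
\begin{equation}\label{eq:sjolin}
\forall t>0,\qquad |\{S^*f>t\}|\leq C\exp\left(-ct/\|f\|_\infty\right).
\end{equation}
This inequality will show that our constructions are optimal, but it is not used in the constructions themselves.

Since $S_nf=O(\log n)$ for bounded $f$, rates of divergence are naturally measured by powers of $\log n$. F. Bayart and Y. Heurteaux studied the size of the corresponding sets for trigonometric series in \cite{BH}.

\begin{definition}
The divergence exponent of $f\in C(G)$ at $x$ is
\[
\delta_f(x)=\limsup_{n\to\infty}\frac{\log^+|S_nf(x)|}{\log\log n}\in[0,1].
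\]
Let $\beta\in(0,1]$. A set $E\subset G$ is $\beta$-thin if, for every $\gamma\in(0,\beta)$, there exist sets $A_N\in\cF_N$ such that
\[
|A_N|\leq\exp(-N^\gamma)\qquad\text{and}\qquad E\subset\limsup_{N\to\infty}A_N .
\]
\end{definition}

\begin{proposition}\label{prop:upper}
For every $f\in C(G)$ and $\beta\in(0,1]$, the set $\{\delta_f\geq\beta\}$ is $\beta$-thin.
\end{proposition}

\begin{proof}
Let $0<\gamma<\gamma'<\beta$ and $A_N=\{\max_{n\leq2^N}|S_nf|>N^{\gamma'}\}\in\cF_N$. A point where $\delta_f\geq\beta$ belongs to infinitely many $A_N$. By \eqref{eq:sjolin}, $|A_N|\leq\exp(-N^\gamma)$ except for finitely many $N$, for which we replace $A_N$ by the empty set.
\end{proof}

\section{Saturating random polynomials}\label{sec:poly}

We return to an arbitrary Vilenkin system. This section is devoted to the following estimate.

\begin{theorem}\label{th:poly}
There exists an absolute constant $c_*>0$ with the following property. For every $N$ and every $A\in\cF_N$ with $0<|A|<1$, there is a polynomial $P$ in the span of $\{\psi_n:n<M_N^2\}$ such that
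\[
\|P\|_\infty\leq1\qquad\text{and}\qquad\forall x\in A,\quad S^*P(x)\geq c_*\log\frac1{|A|} .
\]
\end{theorem}

\begin{remark}
In the Walsh case, \eqref{eq:sjolin} implies that $\min_AS^*P\leq C\log(1/|A|)$ whenever $\|P\|_\infty\leq1$ and $0<|A|\leq1/2$. Thus the theorem is optimal, up to the value of $c_*$, for each such set $A$.
\end{remark}

We will deduce the theorem from a statement in which a small part of $A$ may be lost.

\begin{proposition}\label{prop:step}
There exist absolute constants $\ell_0$ and $C_0$ such that, if $A\in\cF_N$ has measure $e^{-\ell}$ with $\ell\geq\ell_0$, then some subset $B\in\cF_N$ of $A$ satisfies
\[
|B|\leq e^{-2\ell}\qquad\text{and}\qquad\cost_N(A\setminus B)\leq C_0/\ell .
\]
\end{proposition}

Until the end of its proof, we fix $A\in\cF_N$ of measure $e^{-\ell}$, where $\ell\geq200$, and we set
\[
L=\lceil\ell/100\rceil,\qquad K=10^6,\qquad\lambda=200 .
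\]

\subsection{Blocks of scales}

The blocks are defined by a standard stopping time argument on the density, of the kind used in the theory of BMO, see e.g. \cite{GJ}. For a cell $I$, let $d(I)=|A\cap I|/|I|$. We define families $\cG_k$ of disjoint cells by induction, starting from $\cG_0=\{G\}$. The \emph{successors} of $I\in\cG_k$ are the maximal cells $J\subset I$ such that $d(J)\geq2d(I)$, and $\cG_{k+1}$ consists of all successors of the cells of $\cG_k$. Successors are strictly smaller than $I$ and, since $A\in\cF_N$, their generation is at most $N$.

Let $\Omega_k$ be the union of the cells of $\cG_k$. For $x\in\Omega_k$, let $\tau_k(x)$ be the generation of the cell of $\cG_k$ which contains $x$; outside $\Omega_k$, let $\tau_k(x)=+\infty$. The \emph{$k$-th block of scales at $x$} is
\[
\Lambda_k(x)=\{j:\ \tau_k(x)\leq j<\tau_{k+1}(x)\}.
\]
For a given $x$, these blocks are disjoint.

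If $I\in\cG_k$, then $|A\cap I|\geq2d(I)\,|I\cap\Omega_{k+1}|$, so that
\begin{equation}\label{eq:half}
\alpha_I:=\frac{|I\cap\Omega_{k+1}|}{|I|}\leq\frac12 .
\end{equation}
We introduce the following elements of $\cP_N$:
\[
u_I=\frac{\one_{I\cap\Omega_{k+1}}-\alpha_I\one_I}{1-\alpha_I}\quad(I\in\cG_k),\qquad u_k=\sum_{I\in\cG_k}u_I,\qquad V=\sum_{j,k}|\Delta_ju_k|^2 .
\]
By \eqref{eq:half},
\begin{equation}\label{eq:u}
|u_k|\leq\one_{\Omega_k}\qquad\text{and}\qquad u_k=1\ \text{ on }\Omega_{k+1}.
\end{equation}
The function $u_I$ is supported in $I$, has mean zero, and is constant on each successor of $I$. Therefore $\Delta_ju_I$ is supported in $I$, it vanishes if $j$ is less than the generation of $I$, and it vanishes on a successor $J$ if $j$ is at least the generation of $J$. In particular,
\begin{equation}\label{eq:block}
\Delta_ju_k(x)=0\qquad\text{if }j\notin\Lambda_k(x).
\end{equation}

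The next lemma follows from a classical moment argument, see \cite{Gar}.

\begin{lemma}\label{lem:V}
We have $|\{V>42\ell\}|\leq2e^{-3\ell}$.
\end{lemma}

\begin{proof}
The function $v_j=\sum_k|\Delta_ju_k|^2$ is $\cF_{j+1}$-measurable, and $v_j\leq4$ by \eqref{eq:u} and \eqref{eq:block}. Let $Q$ be a cell of generation $i$. By orthogonality, the average of $\sum_{j\geq i}v_j$ on $Q$ is the sum over $k$ of the variances of $u_k$ on $Q$. Let $k_0$ be the largest integer such that $Q$ is contained in a cell of $\cG_{k_0}$. The variance is $0$ if $k<k_0$, and it is at most $1$ if $k=k_0$. The cells of $\cG_{k_0+1}$ which meet $Q$ are contained in $Q$; hence, for $k>k_0$, \eqref{eq:half} and \eqref{eq:u} bound the variance by $|Q\cap\Omega_k|/|Q|\leq2^{k_0+1-k}$. It follows that, for every $i$,
\[
\EE_i\sum_{j\geq i}v_j\leq3,\qquad\text{and therefore}\qquad\EE_{i+1}\sum_{j\geq i}v_j\leq7 .
\]
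We now integrate the inequality $V^m\leq m!\sum_{j_1\leq\dots\leq j_m}v_{j_1}\cdots v_{j_m}$. Summing first over $j_m$ conditionally on $\cF_{j_{m-1}+1}$, and so on, we get $\int V^m\leq m!\,7^m$. Thus $\int e^{V/14}\leq2$, and Markov's inequality gives the result.
\end{proof}

A point of $A$ sees many blocks, unless the density makes large jumps at this point. To make this precise, let us define, for $j<N$,
\[
\rho_j=\frac{\EE_{j+1}\one_A}{\EE_j\one_A},\qquad w_j=\one_{\{\rho_j\geq K\}}\log\rho_j,\qquad W=\sum_{j<N}w_j ,
\]
where $\rho_j=1$ if the denominator vanishes, and $w_j=0$ if $\rho_j<K$. Note that $\EE_j\rho_j=1$ and $0\leq\rho_j\leq p_j$.

\begin{lemma}\label{lem:dich}
We have $A\subset\Omega_{2L}\cup\{W\geq\ell/2\}$.
\end{lemma}

\begin{proof}
Let $x\in A$ be such that $W(x)<\ell/2$, and let $I_0\supset\dots\supset I_\nu$, with $I_k\in\cG_k$, be all the stopping cells that contain $x$. The cell of generation $N$ which contains $x$ has density $1$ and lies in no successor of $I_\nu$, so that $d(I_\nu)>1/2$. Let $k<\nu$ and $j=\tau_{k+1}(x)-1$. By maximality of $I_{k+1}$, the cell of generation $j$ which contains $x$ has density less than $2d(I_k)$. Hence
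\[
d(I_{k+1})\leq2\rho_j(x)\,d(I_k)\leq2Ke^{w_j(x)}d(I_k).
\]
Multiplying these inequalities yields $1/2<(2K)^\nu e^{-\ell/2}$. Since $\log(2K)<15$ and $\ell\geq200$, we obtain $\nu\geq(\ell/2-1)/15\geq\ell/50+2\geq2L$.
\end{proof}

\subsection{The random polynomial}

Let $\sigma=(\sigma_0,\dots,\sigma_{N-1})$ be independent uniform random signs; the symbol $\PP$ refers to these signs. We consider the martingale transform
\[
T=\sum_{j<N}\sigma_j\Delta_j
\]
and the functions $h_k=Tu_k$. The idea is that $Th_k=u_k$ equals $1$ on $\Omega_{k+1}$ whatever the signs, so that $T(\sum_kh_k)$ is large on $\Omega_{2L}$. However, $\sum_kh_k$ is not bounded. We will truncate $h_k$, and then use the next block of scales to bring it back to zero. The error created by this second operation has a random sign.

Let $\theta_k(x)$ be the first $j\leq N$ such that $|\EE_jh_k(x)|>\lambda$, or $N$ if there is none, and let
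\[
g_k=\sum_{j<N}\one_{\{j<\theta_k\}}\,\sigma_j\Delta_ju_k .
\]
Since $\{j<\theta_k\}\in\cF_j$, the terms of this sum are the martingale differences of $g_k$. Hence $g_k$ has mean zero and, with $\theta=\theta_k(x)$,
\begin{equation}\label{eq:g}
|g_k(x)|=|\EE_\theta h_k(x)|\leq\lambda+2,\qquad Tg_k(x)=\EE_\theta u_k(x)\in[-1,1].
\end{equation}
By \eqref{eq:block}, $g_k$ vanishes outside $\Omega_k$. It is also constant on each cell $J\in\cG_{k+1}$, because only the indices $j$ less than the generation of $J$ contribute on $J$.

\begin{definition}
The saturating random polynomial associated with $A$ is
\[
f_\sigma=\sum_{k=0}^{L-1}g_{2k}\,(1-u_{2k+1})\in\cP_N .
\]
\end{definition}

\begin{lemma}\label{lem:f}
For every $\sigma$, the polynomial $f_\sigma$ has mean zero, vanishes on $\Omega_{2L}$, and satisfies $\|f_\sigma\|_\infty\leq2(\lambda+2)$. Moreover,
\begin{equation}\label{eq:Tf}
Tf_\sigma=\sum_{k=0}^{L-1}Tg_{2k}-\sum_{k=0}^{L-1}g_{2k}\,h_{2k+1}.
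\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:u} and \eqref{eq:g}, the $k$-th term of $f_\sigma$ is bounded by $2(\lambda+2)$ and is supported in $\Omega_{2k}\setminus\Omega_{2k+2}$. These sets are disjoint and do not meet $\Omega_{2L}$. Next, if $c_J$ denotes the value of $g_{2k}$ on $J\in\cG_{2k+1}$, then $g_{2k}u_{2k+1}=\sum_Jc_Ju_J$. This function has mean zero and, since $Tu_J$ is supported in $J$, its image under $T$ is $\sum_Jc_JTu_J=g_{2k}h_{2k+1}$.
\end{proof}

We can now exploit the independence of the blocks, as in Section 3 of \cite{EJ}.

\begin{lemma}\label{lem:proba}
There exists an absolute constant $c_0>0$ such that, for every $x\in\Omega_{2L}$ with $V(x)\leq42\ell$,
\[
\PP\big(Tf_\sigma(x)<L/4\big)\leq2e^{-c_0\ell}.
\]
\end{lemma}

\begin{proof}
The blocks $\Lambda_k(x)$ and the real numbers $\Delta_ju_k(x)$ are deterministic, and $V(x)\leq4200L$. By \eqref{eq:block},
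\[
\EE_ih_k(x)=\sum_{j\in\Lambda_k(x),\ j<i}\sigma_j\Delta_ju_k(x).
\]
Thus $\theta_k(x)$ and $g_k(x)$ only depend on the signs $\sigma_j$ with $j\in\Lambda_k(x)$.

We start with the first sum in \eqref{eq:Tf}. For $k<L$, let $\eta_k$ be the indicator of the event $\{\max_i|\EE_ih_{2k}(x)|>\lambda\}$. If $\eta_k=0$, then $Tg_{2k}(x)=u_{2k}(x)=1$. In all cases, \eqref{eq:g} gives $Tg_{2k}(x)\geq1-2\eta_k$. The $\eta_k$ are independent and, by Kolmogorov's maximal inequality,
\[
\sum_{k<L}\PP(\eta_k=1)\leq\frac{V(x)}{\lambda^2}\leq\frac L8 .
\]
Hoeffding's inequality \cite{Hoe} then yields $\PP(\sum_k\eta_k\geq L/4)\leq e^{-L/32}$. Outside this event, the first sum in \eqref{eq:Tf} is at least $L/2$ at $x$.

For the second sum, we condition on the signs of the even blocks. The numbers $g_{2k}(x)$ are then fixed, and
\[
\sum_{k<L}g_{2k}(x)h_{2k+1}(x)=\sum_{k<L}\ \sum_{j\in\Lambda_{2k+1}(x)}\sigma_j\,g_{2k}(x)\,\Delta_ju_{2k+1}(x)
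\]
is a linear combination of independent signs. The squares of its coefficients add up to at most $(\lambda+2)^2V(x)\leq2\cdot10^8L$. By Hoeffding's inequality again, it exceeds $L/4$ with probability at most
\[
\exp\left(-\frac{(L/4)^2}{4\cdot10^8L}\right)\leq\exp(-10^{-10}L).
\]
Since $L\geq\ell/100$, the lemma holds with $c_0=10^{-12}$.
\end{proof}

\begin{proposition}\label{prop:many}
There exist an absolute constant $C_1$ and a set $B_1\in\cF_N$ such that
\[
|B_1|\leq C_1e^{-3\ell}\qquad\text{and}\qquad\cost_N(\Omega_{2L}\setminus B_1)\leq C_1/\ell .
\]
\end{proposition}

\begin{proof}
Let $n(\sigma)=\sum_{j:\,\sigma_j=1}(p_j-1)M_j$ and $P_\sigma=\psi_{n(\sigma)}f_\sigma\in\cP_N$. Lemmas \ref{lem:paley} and \ref{lem:f} give
\[
|S_{n(\sigma)}P_\sigma|=\Big|\sum_{j:\,\sigma_j=1}\Delta_jf_\sigma\Big|=\frac12\,|f_\sigma+Tf_\sigma| ,
\]
which is equal to $|Tf_\sigma|/2$ on $\Omega_{2L}$.

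We draw $q=\lceil3/c_0\rceil$ independent copies $\sigma^1,\dots,\sigma^q$ of $\sigma$. Let $B_0\in\cF_N$ be the set of points of $\Omega_{2L}\cap\{V\leq42\ell\}$ at which $S^*P_{\sigma^i}<L/8$ for all $i$. By Lemma \ref{lem:proba}, a given point belongs to $B_0$ with probability at most $2^qe^{-3\ell}$. By Fubini's theorem, we can fix a realization for which $|B_0|\leq2^qe^{-3\ell}$. Let $B_1=B_0\cup\{V>42\ell\}$. Lemma \ref{lem:V} gives $|B_1|\leq(2^q+2)e^{-3\ell}$, and the family $(8P_{\sigma^i}/L)_{i\leq q}$ shows that $\cost_N(\Omega_{2L}\setminus B_1)\leq16q(\lambda+2)/L$.
\end{proof}

\subsection{Large jumps}

If all the $p_j$ are less than $K$, then $W=0$; a reader interested only in the Walsh system can therefore skip this subsection. A large jump can only occur when $p_j$ is large, and in this case $r_j$ behaves like a variable on the circle. We will apply the logarithmic construction of \cite{KK} one generation at a time. The outcome is a discrete version of a Hardy martingale in the sense of \cite{Garl}.

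\begin{proposition}\label{prop:jumps}
There exists a set $B_2\in\cF_N$ such that
\[
|B_2|\leq e^{-3\ell}\qquad\text{and}\qquad\cost_N\big((A\cap\{W\geq\ell/2\})\setminus B_2\big)\leq40\pi/\ell .
\]
\end{proposition}

\begin{proof}
Let $b_j=\EE_j(\rho_j\one_{\{\rho_j\geq K\}})$ and $B_2=A\cap\{\sum_{j<N}b_j>24\ell\}$. We bound $|B_2|$ with the help of the Hellinger integrals $a_j=\EE_j(\rho_j^{1/2})>0$. Since $\EE_j\rho_j=1$ and $K\geq4$,
\[
1-a_j=\tfrac12\,\EE_j\big((\rho_j^{1/2}-1)^2\big)\geq b_j/8 ,
\]
so that $a_j\leq e^{-b_j/8}$. The product $Y=\prod_{j<N}\rho_j^{1/2}/a_j$ has integral $1$. On $A$, we have $\prod_j\rho_j=e^\ell\geq1$, hence $Y\geq\exp(\sum_jb_j/8)$. Markov's inequality gives $|B_2|\leq e^{-3\ell}$.

On the strip $\Sigma=\{z:|\im z|<\pi/2\}$, the function
\[
\Phi(z)=\log\re e^z=\re z+\log\cos(\im z)
\]
is concave, and $\Phi(z)\leq\re z$. Let $D_j=\lfloor(p_j-1)/2\rfloor$. Starting from $Z_0=0$, we will construct functions $Z_j\in\cP_j$ with values in $\Sigma$ such that
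\begin{align}
Z_{j+1}-Z_j&=\sum_{a=1}^{D_j}c_{j,a}\,r_j^a\qquad\text{with }c_{j,a}\in\cP_j,\label{eq:Z1}\\
\Phi(Z_{j+1})&\geq\Phi(Z_j)+\frac{w_j}{10}-\frac{b_j}{\sqrt K}.\label{eq:Z2}
\end{align}

Assume that $Z_j$ has been constructed. Let $I$ be a cell of generation $j$, let $z$ be the value of $Z_j$ on $I$, and write $p=p_j$ and $D=D_j$. On the $p$ cells $J\subset I$ of generation $j+1$, the character $r_j$ takes equally spaced values $e^{2\pi it_J}$. Let $y\geq0$ be the step function on $\RR/\ZZ$ which, on the arc of length $1/p$ centered at $t_J$, is equal to the value of $w_j/2$ on $J$. On $I$, we have
\[
m:=\int_0^1e^{y(t)}\,dt=\EE_j(e^{w_j/2})\leq1+b_j/\sqrt K .
\]
Let $F$ be the holomorphic function in the unit disc such that $F(0)=e^z$ and $\re F$ is the Poisson integral of $(\re e^z)\,e^y/m$. Since $\re F$ is bounded below by a positive constant, the principal logarithm $H=\log F$ maps the disc into $\Sigma$, and $H(0)=z$. Its imaginary part is bounded, so that $H$ belongs to the Hardy space $H^2$. For almost every $t$, its boundary value $H^*(t)$ at $e^{2\pi it}$ belongs to $\Sigma$ and satisfies
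\[
\Phi(H^*(t))=\Phi(z)+y(t)-\log m .
\]
Let
\[
\kappa(t)=\frac1{D+1}\left(\frac{\sin\pi(D+1)t}{\sin\pi t}\right)^2
\]
be the Fej\'er kernel of degree $D$. We define $Z_{j+1}=(\kappa*H^*)(t_J)$ on $J$. The function $\kappa*H^*$ has the form $z+\sum_{a=1}^Dc_ae^{2\pi iat}$, which gives \eqref{eq:Z1}. Since $\kappa$ is a probability density, $Z_{j+1}$ takes its values in $\Sigma$ and, by Jensen's inequality,
\[
\Phi(Z_{j+1})\geq\Phi(z)+(\kappa*y)(t_J)-\log m\qquad\text{on }J.
\]
Finally, $p/2\leq D+1\leq p$, so that $\kappa(t)\geq4(D+1)/\pi^2\geq p/5$ for $|t|\leq1/(2p)$. Hence $(\kappa*y)(t_J)\geq w_j/10$ on $J$, and \eqref{eq:Z2} follows.

Let $Z=Z_N$, $n=\sum_{j<N}D_jM_j$ and $P=\psi_n\im Z$, so that $P\in\cP_N$ and $\|P\|_\infty\leq\pi/2$. Since $2D_j<p_j$, the sets $r_j^a\Gamma_j$, for $j<N$ and $1\leq|a|\leq D_j$, are pairwise disjoint. By \eqref{eq:Z1}, the projection $\sum_j\Pi_{j,D_j}$ therefore annihilates $Z$ and preserves $\overline Z$. Lemma \ref{lem:paley} and \eqref{eq:Z2} yield
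\[
|S_nP|=\frac{|Z|}2\geq\frac{\Phi(Z)}2\geq\frac W{20}-\frac1{2000}\sum_{j<N}b_j .
\]
On $(A\cap\{W\geq\ell/2\})\setminus B_2$, the right-hand side is at least $\ell/40-24\ell/2000\geq\ell/80$, which proves the bound on the cost.
\end{proof}

\subsection{From most points to all points}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Let $B=A\cap(B_1\cup B_2)$, where $B_1$ and $B_2$ are given by Propositions \ref{prop:many} and \ref{prop:jumps}. If $\ell\geq\ell_0:=\max(200,\log(C_1+1))$, then $|B|\leq(C_1+1)e^{-3\ell}\leq e^{-2\ell}$. By Lemma \ref{lem:dich} and subadditivity, $\cost_N(A\setminus B)\leq(C_1+40\pi)/\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:poly}]
Let $\ell=\log(1/|A|)$. If $\ell<\ell_0$, then $\cost_N(A)\leq1\leq\ell_0/\ell$. Otherwise, we apply Proposition \ref{prop:step} to $A$, then to the set $B$ that it supplies, and so on. We get sets $A=A_0\supset A_1\supset\cdots$ in $\cF_N$ such that
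\[
|A_i|\leq e^{-2^i\ell}\qquad\text{and}\qquad\cost_N(A_i\setminus A_{i+1})\leq\frac{C_0}{2^i\ell}.
\]
A non-empty element of $\cF_N$ has measure at least $1/M_N$, so the empty set is reached after finitely many steps. Hence $\cost_N(A)\leq2C_0/\ell$. In both cases, Lemma \ref{lem:concat} gives the required polynomial.
\end{proof}

\section{Saturating random series and prevalence}\label{sec:prev}

We use the notion of prevalence introduced in \cite{Chr} and \cite{HSY}.

\begin{definition}
A subset of $X$ is prevalent if it contains a Borel set $\cB$ with the following property: There exists a random element $R$, with values in a compact subset of $X$, such that for every $g\in X$, almost surely, $g+R\in\cB$. A property which holds on a prevalent set is said to hold for almost every $f\in X$.
\end{definition}

Prevalent sets are dense, and they are stable under countable intersections, see \cite{HSY}.

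\subsection{Saturating random series}

We now assemble a sequence of polynomials into a real continuous function. As in \cite{EJ}, the random element $R$ is the series itself. Here the randomness bears on the frequencies at which the polynomials are placed, which prevents a fixed function $g$ from cancelling them at any point.

\begin{proposition}\label{prop:series}
For $m\geq1$, let $P_m\in\cP_{N_m}$ and $\mu_m=M_{N_m}$, and assume that $\sum_m\|P_m\|_\infty<\infty$. Then almost every $f\in X$ satisfies, for all $m$ large enough,
\begin{equation}\label{eq:lower}
\forall x\in G,\qquad\max_{n\leq2m^2\mu_m^3}|S_nf(x)|\geq\frac14S^*P_m(x)-1 .
\end{equation}
\end{proposition}

\begin{proof}
For each $m$, condition \eqref{eq:lower} defines a closed subset of $X$. The set $\cB$ of functions which satisfy it for all large $m$ is therefore a Borel set.

Let us fix $m$, and write $N=N_m$, $\mu=\mu_m$ and $\chi_k=\psi_{k\mu}$. By \eqref{eq:shift}, the indices in $[k\mu,(k+1)\mu)$, which we call the $k$-th window, correspond to the coset $\chi_k\Gamma_N$. Let $\omega_k=\overline{\chi_k}^{\,2}$ if $\chi_k^2\in\Gamma_N$, and $\omega_k=0$ otherwise. Since $\omega_k$ takes at most $\mu+1\leq2\mu$ values, there is a set $\mathcal K_m$ of $m^2\mu$ integers in $[0,2m^2\mu^2)$ on which it takes a single value $\omega$. For $P\in\cP_N$ and $k\in\mathcal K_m$, the part of the Fourier series of $\re(\chi_kP)$ which lies in the $k$-th window is $\chi_k\,\Theta(P)$, where
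\[
\Theta(P)=\tfrac12\,(P+\omega\overline P)\in\cP_N .
\]
We have $P=\Theta(P)+i\,\Theta(-iP)$, so that
\begin{equation}\label{eq:theta}
S^*P_m\leq S^*\Theta(P_m)+S^*\Theta(-iP_m).
\end{equation}
For $\ep\in\{1,-i\}$ and $k\in\mathcal K_m$, we choose $Q_{m,\ep,k}\in X$ such that
\begin{equation}\label{eq:approx}
\|Q_{m,\ep,k}\|_\infty\leq\|P_m\|_\infty\qquad\text{and}\qquad\|Q_{m,\ep,k}-\re(\ep\chi_kP_m)\|_2\leq\mu^{-1/2}.
\end{equation}
If $X=C(G)$, we take $\re(\ep\chi_kP_m)$ itself. If $X=C([0,1])$, we interpolate this step function linearly on short intervals around its jumps.

Let the $k_{m,\ep}$ be independent random variables, each uniformly distributed on the corresponding set $\mathcal K_m$, and let
\[
R=\sum_{m\geq1}\ \sum_{\ep\in\{1,-i\}}Q_{m,\ep,k_{m,\ep}} .
\]
The series converges in $X$, uniformly with respect to the choice of the $k_{m,\ep}$. Thus $R$ is a continuous function on a product of finite sets, and its range is compact.

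Let $g\in X$, $f=g+R$ and $C_g=\|g\|_\infty+2\sum_m\|P_m\|_\infty$. For given $m$ and $\ep$, the function $h=f-Q_{m,\ep,k_{m,\ep}}$ is independent of $k_{m,\ep}$, and $\|h\|_2\leq C_g$. Call a window \emph{bad} if the sum of the $|\widehat h(n)|$ over this window exceeds $1$. By the Cauchy--Schwarz inequality, the sum of the $|\widehat h(n)|^2$ over a bad window exceeds $1/\mu$, so that there are at most $\mu C_g^2$ bad windows. The probability that the window of index $k_{m,\ep}$ is bad is therefore at most $C_g^2/m^2$. By the Borel--Cantelli lemma, almost surely, this happens for only finitely many pairs $(m,\ep)$.

Assume that the window of index $k=k_{m,\ep}$ is not bad. In this window, the moduli of the coefficients of the difference which appears in \eqref{eq:approx} also add up to at most $1$. Hence, for $0\leq n\leq\mu$, we have everywhere on $G$
\[
\big|S_{k\mu+n}f-S_{k\mu}f-\chi_k\,S_n\Theta(\ep P_m)\big|\leq2 .
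\]
Since $k\mu+n\leq2m^2\mu^3$, it follows that
\[
2\max_{n\leq2m^2\mu^3}|S_nf|\geq S^*\Theta(\ep P_m)-2 .
\]
When this holds for both values of $\ep$, \eqref{eq:theta} implies \eqref{eq:lower}. Thus $g+R\in\cB$ almost surely.
\end{proof}

\subsection{Divergence on a prescribed set}

We can now state and prove the main result.

\begin{theorem}\label{th:main}
Consider any Vilenkin system, and let $E\subset G$ be a set of measure zero. There exists a real continuous function $f\in X$ such that
\[
\forall x\in E,\qquad\limsup_{n\to\infty}|S_nf(x)|=+\infty .
\]
Moreover, almost every $f\in X$ has this property.
\end{theorem}

\begin{proof}
Since $E$ is a null set, there is a sequence of cells, whose measures add up to at most $e^{-4}$, such that each point of $E$ belongs to infinitely many of them. We cut this sequence into consecutive non-empty finite groups, in such a way that the measures of the cells of the $m$-th and later groups add up to at most $\exp(-4^m)$. Let $A_m$ be the union of the $m$-th group. Then $E\subset\limsup_mA_m$, and Theorem \ref{th:poly} supplies polynomials $P_m$ such that
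\[
\|P_m\|_\infty\leq2^{-m}\qquad\text{and}\qquad S^*P_m\geq c_*2^m\ \text{ on }A_m .
\]
By Proposition \ref{prop:series}, almost every $f\in X$ satisfies $S^*f\geq c_*2^{m-2}-1$ on $A_m$ for all large $m$. For such an $f$, we have $S^*f=+\infty$ on $E$.
\end{proof}

The Walsh--Fourier series of an $L^2$ function converges almost everywhere by \cite{Bil}. Together with Remark \ref{rem:interval}, this gives the full analogue of the trigonometric result.

\begin{corollary}
For the Walsh system, a subset of $[0,1)$ is a set of divergence for $C([0,1])$ if and only if it has measure zero. The same equivalence holds for subsets of the dyadic group $G$ and the space $C(G)$.
\end{corollary}

Since Theorem \ref{th:poly} has the optimal order, it also yields the converse of Proposition \ref{prop:upper}.

\begin{theorem}\label{th:rate}
Consider the Walsh system, and let $\beta\in(0,1]$ and $E\subset G$. The following conditions are equivalent:
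\begin{enumerate}
\item[(i)] $E$ is $\beta$-thin;
\item[(ii)] almost every $f\in X$ satisfies $\delta_f\geq\beta$ at every point of $E$;
\item[(iii)] some $f\in X$ satisfies $\delta_f\geq\beta$ at every point of $E$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (ii) implies (iii), and (iii) implies (i) by Proposition \ref{prop:upper}. Assume (i), let $\gamma\in(0,\beta)$, and let $A_N$ be the corresponding sets. The sets
\[
A'_m=\bigcup_{2^{m-1}<N\leq2^m}A_N\in\cF_{2^m}
\]
satisfy $E\subset\limsup_mA'_m$ and, for $m$ large enough, $|A'_m|\leq\exp(-2^{m\gamma}/4)$. For these $m$, Theorem \ref{th:poly} supplies $P_m\in\cP_{2^{m+1}}$ such that
\[
\|P_m\|_\infty\leq m^{-2}\qquad\text{and}\qquad S^*P_m\geq\frac{c_*2^{m\gamma}}{4m^2}\ \text{ on }A'_m .
\]
We set $P_m=0$ for the remaining $m$, and when $A'_m$ is empty. We apply Proposition \ref{prop:series} with $\mu_m=2^{2^{m+1}}$, so that the indices in \eqref{eq:lower} are at most $2^{2^{m+3}}$. For almost every $f$ and every $x\in E$, there are then infinitely many $m$ such that
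\[
\max_{n\leq2^{2^{m+3}}}|S_nf(x)|\geq\frac{c_*2^{m\gamma}}{16m^2}-1 .
\]
This implies that $\delta_f(x)\geq\gamma$. Letting $\gamma$ increase to $\beta$ along a sequence gives (ii).
\end{proof}

\section{Failure of residuality}\label{sec:baire}

For the wavelet series of \cite{EJ}, maximal divergence is both prevalent and residual. In our problem, the two notions can give opposite answers.

\begin{proposition}\label{prop:baire}
Consider the Walsh system, and let $E$ be a dense $G_\delta$ subset of $G$. The set of functions $f\in C(G)$ whose series converges at some point of $E$ is residual in $C(G)$.
\end{proposition}

\begin{proof}
We use the Banach--Mazur game, in which two players alternately choose non-empty open subsets of $C(G)$, each contained in the previous one. A set is residual if the second player can force the intersection of the moves to be contained in it, see Theorem 8.33 of \cite{Kec}.

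Write $E=\bigcap_kU_k$, where the $U_k$ are open and dense. In reply to the $k$-th move $O_k$ of the opponent, the second player picks a polynomial $f_k\in O_k$, a cell $I_k\subset U_k$ and a radius $\eta_k\in(0,2^{-k}]$, and plays the open ball of center $f_k$ and radius $\eta_k$. The radius is chosen last, so small that this ball lies in $O_k$ and that
\begin{equation}\label{eq:game}
\|h\|_\infty\leq\eta_k\quad\Longrightarrow\quad|\{S^*h>2^{-k}\}|<|I_k| ,
\end{equation}
which is possible by \eqref{eq:sjolin}. The cell $I_1\subset U_1$ is arbitrary. For $k\geq1$, the set $I_k\cap\{S^*(f_{k+1}-f_k)\leq2^{-k}\}$ is not empty by \eqref{eq:game}, and it is open because $f_{k+1}-f_k$ is a polynomial. The cell $I_{k+1}$ is chosen in the intersection of this set with $U_{k+1}$.

If $f$ belongs to all the balls, then $f_k\to f$ uniformly. By compactness, the cells $I_k$ have a common point $x$, which belongs to $E$. We have
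\[
S_nf(x)=S_nf_1(x)+\sum_{k\geq1}S_n(f_{k+1}-f_k)(x).
\]
The $k$-th term of the series is bounded by $2^{-k}$ and tends to $f_{k+1}(x)-f_k(x)$ when $n\to\infty$. Hence $S_nf(x)\to f(x)$.
\end{proof}

\begin{remark}
If $E$ is a dense $G_\delta$ set of measure zero in the dyadic group, the functions whose Walsh series diverges at every point of $E$ thus form a subset of $C(G)$ which is both prevalent and meagre. In particular, Theorem \ref{th:main} cannot be obtained by exhibiting a residual set of such functions.
\end{remark}

\end{document}
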